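\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\sE}{\mathscr E}
\newcommand{\sM}{\mathscr M}
\newcommand{\sU}{\mathscr U}
\newcommand{\sV}{\mathscr V}
\newcommand{\bu}{\mathbf u}
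\newcommand{\bV}{\mathbf V}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}

\keywords{Elliptic divisibility sequences, integral points, Vojta's conjecture,
transcendental numbers}
\subjclass[2020]{Primary: 11J97. Secondary: 11G05, 11J81, 14G40.}

\begin{document}
\title[Sums of elliptic denominators]{Sums of elliptic denominators and
diophantine approximation on torus torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B(P)^2$ be the denominator of the first coordinate of a rational point $P$
on an elliptic curve. Vojta's conjecture predicts that sums of the numbers
$B(P)$, like sums of $S$-units, exhibit almost no cancellation. We prove this,
and more generally the corresponding inequality for integral points on any
$\mathbb G_m^r$-torsor over an abelian variety. The approximation theorems of
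Evertse, Faltings, and Vojta cover the case in which the torsor is a group. It
follows that $B(P)-B(Q)=a$ has finitely many solutions for each $a\neq0$, and
that the greatest prime factor of $B(P)+a$ tends to infinity. We also prove that
$\sum_k 1/B(n_kP)$ is transcendental whenever $P$ has infinite order and
$n_{k+1}/n_k\geq c>1$; Roth's theorem gives this for $c>\sqrt3$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $E/\Q$ be an elliptic curve given by a Weierstrass equation with integer
coefficients. For $P\in E(\Q)\setminus\{O\}$, the denominator of the first
coordinate of $P$ is the square of a positive integer $B(P)$. When $P$ has
infinite order, $B_n=B(nP)$ is called an elliptic divisibility sequence. For
$S$-units, Evertse \cite{Eve84} and van der Poorten and Schlickewei \cite{PS82}
proved that a sum without vanishing subsums is almost as large as its largest
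term. Vojta's Main Conjecture \cite[Conjecture~3.4.3]{Voj87} predicts, away from
a proper Zariski closed set, a positive answer to the following:

\begin{question}\label{q}
Does the same lower bound hold for sums of the numbers $B(P)$? For instance, are
there only finitely many solutions of $B(P)-B(Q)=1$?
\end{question}

Our main result, Theorem~\ref{thm:general} below, answers this for any number of
terms, at any place, and for abelian varieties of any dimension. Two of its
simplest consequences are:

\begin{theorem}\label{thm:elliptic}
Let $E$ and $E'$ be elliptic curves as above, let $a,b$ be non-zero integers, and
let $\epsilon>0$.
\begin{itemize}
\item[(i)] All but finitely many pairs of non-zero points $P\in E(\Q)$,
$Q\in E'(\Q)$ with $aB(P)\neq bB(Q)$ satisfy
$$|aB(P)-bB(Q)|\geq\max\{B(P),B(Q)\}^{1-\epsilon}.$$
\item[(ii)] Let $S$ be a finite set of primes. For all but finitely many
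$P\in E(\Q)$, the largest divisor of $B(P)+a$ composed of primes in $S$ is at
most $B(P)^\epsilon$.
\end{itemize}
\end{theorem}

Erd\H{o}s and Graham \cite[Chapter~7]{EG80} asked about the arithmetic nature of
lacunary sums of reciprocals of Fibonacci numbers. We settle the elliptic version
of their problem for every gap ratio. Let $\hat h$ be the N\'eron--Tate height
and $h$ the absolute logarithmic Weil height.

\begin{theorem}\label{thm:series}
Let $c>1$ and let $P_1,P_2,\ldots\in E(\Q)$ be points of infinite order with
$\hat h(P_{k+1})\geq c\,\hat h(P_k)$ for every $k$. Let $c_1,c_2,\ldots$ be
non-zero elements of a number field contained in $\C$ with
$h(c_k)=o(\hat h(P_k))$. Then $\sum_{k\geq1}c_k/B(P_k)$ is transcendental. In
particular, $\sum_{k\geq1}1/B_{n_k}$ is transcendental whenever
$\inf_k n_{k+1}/n_k>1$.
\end{theorem}

Earlier work related to these statements is of three kinds.

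\medskip

The first concerns the numbers $B(P)$ themselves and is mostly multiplicative.
Siegel proved that $\log B(P)/\hat h(P)$ tends to a positive limit as
$\hat h(P)\to\infty$; see \cite[\S IX.3]{Sil09}. Silverman \cite{Sil88} obtained
primitive divisors, and multiplicative relations have recently been studied in
\cite{BBHOS25,Bha26}. The divisibility properties behind those papers are lost on
passing from $B(P)$ to $B(P)+1$.

\medskip

The second concerns lacunary series. Corvaja and Zannier \cite{CZ02} applied the
Subspace Theorem to lacunary sums of $S$-units, and Nguyen \cite{Ngu20} applied it
to reciprocals of Fibonacci numbers with $\inf n_{k+1}/n_k>2$. In both cases the
terms can be expanded in $S$-units, which is not possible for $1/B_n$. Since
$\log B_n$ grows like $n^2$, Roth's theorem gives the last assertion of
Theorem~\ref{thm:series} when $\inf n_{k+1}/n_k>\sqrt3$.

\medskip

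The third, which is the closest to this paper, is diophantine approximation on
algebraic groups. Besides the result for tori quoted above, it includes the
theorems of Faltings \cite[Theorem~2]{Fal91} for abelian varieties and of Vojta
\cite[\S3]{Voj99} for semiabelian varieties. These do not answer
Question~\ref{q}, because $B$ is not a rational function on a semiabelian
variety. It is a function on a $\mathbb G_m$-torsor of non-zero degree over $E$.

\medskip

Let $K$ be a number field, let $A/K$ be an abelian variety of dimension $g\geq0$,
and let $\cL_1,\ldots,\cL_r$ be \emph{arbitrary} line bundles on $A$. For
$e\in\Z^r$ put $\cL^e=\bigotimes_j\cL_j^{e_j}$, and let
$$\pi:T=\Spec_A\bigoplus_{e\in\Z^r}\cL^e\longrightarrow A$$
be the associated $\mathbb G_m^r$-torsor. A rational section of $\cL^e$ defines a
rational function on $T$, which we call \emph{homogeneous of weight $e$}. Let $S$
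be a finite set of places of $K$ containing the archimedean ones. A subset of
$T(K)$ is \emph{$S$-integral} if it consists of $\cO_S$-points of some model of
$T$ of finite type over $\cO_S$. Let $H=\exp h$ be the height attached to a
locally closed embedding of $T$ in a projective space; the choice will not
matter.

\begin{theorem}\label{thm:general}
Let $\Sigma\subset T(K)$ be $S$-integral, let $f_1,\ldots,f_N$ be homogeneous
rational functions on $T$, let $v$ be a place of $K$, and let $\epsilon>0$. There
is $c>0$ such that
\begin{equation}\label{eq:main}
|f_1(x)+\cdots+f_N(x)|_v\geq c\,H(x)^{-\epsilon}\max_i|f_i(x)|_v
\end{equation}
for every $x\in\Sigma$ at which all the $f_i$ are regular and no non-empty subsum
of $f_1(x)+\cdots+f_N(x)$ vanishes.
\end{theorem}

The constant $c$ is ineffective. The natural $(\bP^1)^r$-bundle compactifying $T$
has trivial log canonical class, and this is why Vojta's conjecture predicts
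\eqref{eq:main} outside a proper closed subset.

\begin{example}
For $A=0$, Theorem~\ref{thm:general} is the inequality for $S$-units. For $r=0$,
$f_1=f$, and $f_2=1-f$, it says that $|f(P)|_v\ll H(P)^\epsilon$ for every
rational function $f$ on $A$, which is a form of Faltings' theorem. The
semiabelian case is the one in which every $\cL_j$ is algebraically trivial.
\end{example}

\begin{example}\label{ex:cone}
The torsor $T_E$ attached to $\cO_E(O)$ is the complement of the origin in the
affine surface
$$Y^2+a_1XYW+a_3YW^3=X^3+a_2X^2W^2+a_4XW^4+a_6W^6,$$
where the $a_i$ are the Weierstrass coefficients of $E$. The function $W$ is
homogeneous of weight $1$. Writing a rational point as $P=(X/W^2,Y/W^3)$ in
lowest terms with $W>0$, we get an integral point $x_P$ of $T_E$ with
$W(x_P)=B(P)$ and $h(x_P)=O(\hat h(P)+1)$. Products of such torsors and of copies
of $\mathbb G_m$ are again torsors. So Theorem~\ref{thm:general} applies to any
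sum whose terms are products of $S$-units and powers of elliptic denominators,
such as $B_n-2^m$.
\end{example}

\begin{example}
Let $P=(0,0)$ on $y^2+y=x^3-x$. The terms $B_n$ with $n$ odd are the Somos-4
numbers $1,1,2,3,7,23,59,\ldots$. By Theorem~\ref{thm:series}, the sum of the
reciprocals of any lacunary subsequence of them is transcendental.
\end{example}

We use the method of Vojta \cite{Voj91} and Faltings \cite{Fal91}, with sections
represented by tuples of polynomials as in Bombieri's version \cite{Bom90}. On a
group, that method rests on the small height of differences $a_1x_1-a_2x_2$.
There is no subtraction on $T$. If one tries to compare the fibre coordinates of
two points, one meets a line bundle on $A^2$ with hermitian form
$\mathsf L(\zeta_1)-\mathsf L(\zeta_2)$, and this is not dominated by any form in
$\zeta_1-\zeta_2$. However, it vanishes on the diagonal. We can therefore let the
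degree $\Lambda$ in the fibres be as large as we like at the cost of a
\emph{fixed} ample bundle, provided that the degree in the differences is chosen
after $\Lambda$ (Lemma~\ref{lem:nef}). This order of choices requires knowing in
advance the subvariety on which we work. So instead of the usual descending
induction, we impose at the outset every algebraic relation of negligible height
satisfied by the points. The same construction yields an inequality of Roth type
whose exponent does not depend on the target (Proposition~\ref{prop:Roth}), and
this is what allows every $c>1$ in Theorem~\ref{thm:series}.

\section{The Product Theorem}
Absolute values on $K$ are normalized as in \cite[Chapter~1]{BG06}. The product
formula holds, and a non-zero vector $a$ over $K$ has projective height
$h(a)=\sum_w\log\|a\|_w$, where $\|a\|_w=\max_i|a_i|_w$. The height of a
polynomial or a linear form is that of its vector of coefficients. The height of
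a point $z$ of affine space is that of $(1,z)$. Put
$\epsilon_w=[K_w:\R]/[K:\Q]$ if $w$ is archimedean and $\epsilon_w=0$ otherwise,
so that $|a_1+\cdots+a_N|_w\leq N^{\epsilon_w}\max_i|a_i|_w$.

We need two results. The first follows from the Siegel lemma of Bombieri and
Vaaler \cite[Theorem~2.9.4]{BG06} and Hadamard's inequality.

\begin{theorem}[Siegel's lemma]\label{thm:Siegel}
Let $W\neq0$ be a subspace of $K^N$ such that $W\otimes\bar K$ is cut out by
linear forms over $\bar K$ of height at most $h_0$. Then $W$ contains a non-zero
vector of height at most
$$\frac{N}{\dim W}(h_0+\log N)+\log|\mathrm{disc}\,K|.$$
\end{theorem}

Let $D_1,\ldots,D_m$ be positive integers and consider a non-zero power series in
$m$ blocks of variables. Its \emph{index} with respect to $(D_i)$ is the least
value of $\sum_i|\mu_i|/D_i$ over the exponents $\mu=(\mu_1,\ldots,\mu_m)$
occurring in it, where $|\mu_i|$ is the total degree in the $i$th block. The
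index of a polynomial at a point is that of its Taylor expansion.

\begin{theorem}[Product Theorem]\label{thm:product}
Given $m\geq2$, $\nu\geq1$, and $\sigma>0$, there is $c>0$ with the following
property. Let $F$ be a non-zero polynomial over $K$ in $m$ blocks of $\nu$
variables, of degree at most $D_i$ in the $i$th block, where $D_i\geq cD_{i+1}$
for $i<m$. Suppose that $F$ has index at least $\sigma$ with respect to $(D_i)$
at $(y_1,\ldots,y_m)\in(K^\nu)^m$. Then some $y_i$ is a zero of a non-zero
polynomial $Q$ over $K$ with
$$\deg Q\leq c,\qquad D_i\,h(Q)\leq c\,(h(F)+D_1+\cdots+D_m).$$
\end{theorem}

This is due to Faltings \cite[\S3]{Fal91}; see also the Corollary in
\cite[\S1]{Eve95}. Those references place some $y_i$ on a proper subvariety of
$\bP^\nu$, defined over an extension of bounded degree, whose degree and height
satisfy bounds of this shape. One obtains $Q$ by specializing its Chow form and
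taking the norm to $K$.

\section{Preliminary results and the auxiliary construction}\label{sec:prelim}
Fix a place $v$ of $K$, a non-principal ultrafilter $\sU$ on $\N$, and positive
real numbers $h_n\to\infty$. Limits in $n$ are taken along $\sU$, and ``almost
all $n$'' means all $n$ in some member of $\sU$. For an element $a=(a_n)$ of the
ultrapower of $K$, put $\hgt(a)=\lim h(a_n)/h_n$. Define the fields
$$\K=\{a:\hgt(a)<\infty\}\supset\K_0=\{a:\hgt(a)=0\}\supset K.$$
(Such fields go back to Robinson and Roquette \cite{RR75}; the elements of $\K_0$
are the moving targets of \cite{Voj96}.) The formula
$$\omega(a)=-\lim\frac{\log|a_n|_v}{h_n}$$
defines a real valuation on $\K$. It is trivial on $\K_0$, because
$|\omega(a)|\leq\hgt(a)$ for $a\neq0$. The height of a root of a polynomial is
bounded by the height of the polynomial plus a constant depending on the degree,
so $\K_0$ is algebraically closed in $\K$. Hence the Zariski closure over $\K_0$
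of a $\K$-point is geometrically integral.

A finitely generated $K$-subalgebra of $\K_0$ specializes to $K$ at almost all
$n$, and any given non-zero element remains non-zero at almost all $n$. Thus a
geometrically integral quasi-projective variety $Y$ over $\K_0$ gives, for almost
all $n$, a geometrically integral variety $Y_n$ over $K$ of the same dimension
and degree. Identities between functions, \'etale maps, and bases of finite
extensions of function fields specialize in the same way. We use this without
further comment.

\medskip

All of our use of Theorems~\ref{thm:Siegel} and~\ref{thm:product} is contained in
the next statement.

\begin{proposition}\label{prop:machine}
Let $u=(u_n)$ be a $\K$-point of an affine space whose Zariski closure $Y$ over
$\K_0$ has dimension $\nu\geq1$. Let $m\geq2$ and $c_1\geq1$ be integers. There
exist $\delta>0$ and $I\in\sU$ for which the following holds.

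Let $n_1,\ldots,n_m\in I$ satisfy $h_{n_i}\leq\delta h_{n_{i+1}}$ for $i<m$, and
let $d_1,\ldots,d_m$ be positive integers and $\Theta$ a real number with
$\Theta/2\leq d_ih_{n_i}\leq\Theta$. Put $\bY=\prod_iY_{n_i}$ and
$\bu=(u_{n_1},\ldots,u_{n_m})$. Suppose we are given:
\begin{itemize}
\item[(a)] a $K$-morphism $\psi:\bY\to\bP^q$ with $q\leq c_1$ such that
$h(\psi(z))\leq c_1\sum_id_i(1+h(z_i))$ for all
$z=(z_1,\ldots,z_m)\in\bY(\bar K)$;
\item[(b)] two sets $\sM,\sM'$ of monomials in the coordinates, of degree at most
$c_1d_i$ in the $i$th block.
\end{itemize}
Let $W$ be the space of tuples $(G_0,\ldots,G_q)$ of functions on $\bY$ such that
each $G_j$ lies both in the $K$-span of $\sM$ and in that of $\sM'$, and
$(G_j(z))_j$ lies on the line $\psi(z)$ for every $z$. If
$\dim W\geq c_1^{-1}(d_1\cdots d_m)^\nu$, then
$$h(\psi(\bu))\leq\sum_{w\neq v}\log\max_{M\in\sM}|M(\bu)|_w
+\log\max_{M\in\sM'}|M(\bu)|_v+\frac\Theta2.$$
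\end{proposition}

\begin{proof}
Implied constants depend only on $K$, $u$, $m$, and $c_1$. Among the coordinates
$u^{(l)}$ of $u$, choose a transcendence basis $y$ of $\K_0(u)/\K_0$. For each
$l$ let $\Pi_l\in\K_0[y][U]$ be irreducible with $\Pi_l(y,u^{(l)})=0$; then
$\partial_U\Pi_l(y,u^{(l)})\neq0$. Let $\Pi_*\in\K_0[y]$ be the product of the
leading coefficients of the $\Pi_l$, so that each $\Pi_*u^{(l)}$ is integral over
$\K_0[y]$. Let $\kappa_n$ be $1$ plus the sum of the heights of the
specializations at $n$ of the coefficients of the $\Pi_l$.

We will choose $\sigma\in(0,1)$ small, then $\delta$ small, and then $I$. We may
assume that for $n\in I$ we have $\kappa_n\leq\delta h_n$ and $h(u_n)=O(h_n)$,
that the non-vanishing statements above specialize, and that $y:Y_n\to\bA^\nu$ is
\'etale at $u_n$. In particular
$$\sum_id_i\leq\sum_id_i\kappa_{n_i}\leq m\delta\Theta.$$

\emph{Step 1: a small element of $W$.} The equations $\Pi_l=0$ show that the
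polynomials of degree at most $D$ span a space of dimension $O(D^\nu)$ on $Y_n$.
Choose subsets of $\sM$ and of $\sM'$ which are bases of their spans on $\bY$.
Writing each $G_j$ in both bases identifies $W$ with a subspace of $K^N$, where
$N=O((d_1\cdots d_m)^\nu)$. Over $\bar K$, this subspace is defined by the
following conditions at the points $z$ of any Zariski dense subset of $\bY$: the
two expressions for each $G_j(z)$ agree, and
$\psi_j(z)G_{j'}(z)=\psi_{j'}(z)G_j(z)$.

We use the points at which the $y$-coordinates are roots of unity and
$\Pi_*\neq0$ in every block. They satisfy $h(z_i)=O(\kappa_{n_i})$, so by (a) and
(b) the resulting linear forms have height $O(\delta\Theta)$. By
Theorem~\ref{thm:Siegel}, there is a non-zero $(G_j)\in W$ whose vector of
coefficients $a\in K^N$ has $h(a)=O(\delta\Theta)$. We may suppose that
$\psi_0(\bu)\neq0$. Then $G_j=G_0\psi_j/\psi_0$ near $\bu$, and so $G_0\neq0$.

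\emph{Step 2: the index.} The differences between the $y$-coordinates and their
values at $\bu$ are local parameters on $\bY$; call them $\zeta$. We claim that
the expansion of $G_0$ in $\zeta$ has index less than $\sigma$ with respect to
$(d_i)$.

Let $\mathbf y$ denote the $m$ blocks of $y$-coordinates. Multiply $G_0$ by
$\Pi_*^{c_1d_i}$ in the $i$th block, for every $i$, to get a function $G^*$
integral over $K[\mathbf y]$. Let $F\in K[\mathbf y]$ be its norm from $K(\bY)$,
an extension of degree $O(1)$. Then $F\neq0$, and $F/G^*\in K[\mathbf y,G^*]$ by
the Cayley--Hamilton theorem. So the index of $F$ is at least that of $G_0$.

We bound the conjugates of $G^*$ by means of the monic equations for the
$\Pi_*u^{(l)}$. Doing so for the degree in the $i$th block shows that $F$ has
degree at most $c_2d_i$ in that block, for an integer $c_2=O(1)$. Doing so for
the Gauss norm at each finite place, and for the values on the unit torus at each
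infinite place, gives
$$h(F)=O\Big(h(a)+\sum_id_i\kappa_{n_i}\Big)=O(\delta\Theta).$$
Let $c$ be the constant of Theorem~\ref{thm:product} for $(m,\nu,\sigma/c_2)$. We
have $d_i/d_{i+1}\geq1/(2\delta)\geq c$ if $\delta$ is small. If the claim fails,
then some $y_{n_i}$ is a zero of a non-zero polynomial of degree at most $c$ and
height $O(c\delta h_{n_i})$.

On the other hand, there is $\delta_0>0$ such that for almost all $n$, no
non-zero polynomial over $K$ of degree at most $c$ and height at most
$\delta_0h_n$ vanishes at $y_n$. Otherwise, taking such a polynomial of least
height for each $n$ and scaling one coefficient to $1$, we would get an algebraic
relation for $y$ over $\K_0$. This proves the claim for suitable $\delta$ and
$I$.

\emph{Step 3: the Taylor coefficients.} A coordinate which is zero in $\K$
vanishes on $Y$ and can be ignored. Write the expansion of any other coordinate
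at $u_n$ as $u_n^{(l)}(1+\theta(\zeta))$. Dividing the equation $\Pi_l=0$ by
$u_n^{(l)}\partial_U\Pi_l(y_n,u_n^{(l)})$ puts it in the form
$\theta=\Phi(\zeta,\theta)$. Here $\Phi$ is a polynomial of bounded degree in
which the monomials $1$ and $\theta$ do not occur, and its coefficients have
height $O(h_n)$.

By induction, the coefficient of $\zeta^\mu$ in $\theta$ is a polynomial of
degree at most $2|\mu|-1$ in the coefficients of $\Phi$, with non-negative
integer coefficients. These integers have sum $e^{O(|\mu|)}$, since the solution
converges when all the coefficients of $\Phi$ are replaced by $1$. So there are
$R_{n,w}\geq1$ with $\sum_w\log R_{n,w}=O(h_n)$ such that, for every coordinate,
the coefficient of $\zeta^\mu$ in $\theta$ has $w$-adic absolute value at most
$R_{n,w}^{|\mu|}$. If $M$ is a monomial as in (b) and $|\mu_i|\leq d_i$ for all
$i$, it follows that the coefficient of $\zeta^\mu$ in $M$ has $w$-adic absolute
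value at most
\begin{equation}\label{eq:Taylor}
|M(\bu)|_w\;e^{O(\epsilon_w\delta\Theta)}\prod_iR_{n_i,w}^{|\mu_i|}.
\end{equation}

Choose an exponent $\mu$ which realizes the index of $G_0$, and let $\gamma_j$ be
the coefficient of $\zeta^\mu$ in $G_j$. Then $\gamma_0\neq0$ and
$\gamma_j=\gamma_0\psi_j(\bu)/\psi_0(\bu)$, so that
$h(\psi(\bu))=\sum_w\log\max_j|\gamma_j|_w$. Estimate the $\gamma_j$ by
\eqref{eq:Taylor}, using $\sM'$ at $v$ and $\sM$ elsewhere. Since
$\sum_i|\mu_i|h_{n_i}\leq\sigma\Theta$, we get the required inequality with
$O((\sigma+\delta)\Theta)$ in place of $\Theta/2$. It remains to take $\sigma$
and $\delta$ small.
\end{proof}

We now turn to the torsor. Write $|e|$ for the maximum norm of $e\in\R^r$. Let
$\bar T$ be the fibre product over $A$ of the bundles $\bP(\cO\oplus\cL_j)$.
Choose a symmetric very ample line bundle $\cH$ on $A$, so positive that
$\cH\otimes\cL^e$ is generated by global sections for $|e|\leq1$ and that
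$$\cO(1):=\pi^*\cH\otimes\cO_{\bar T}(\bar T\setminus T)$$
is very ample. For $D\geq0$ we have
$\pi_*\cO(D)=\bigoplus_{|e|\leq D}\cH^D\otimes\cL^e$, compatibly with base
change. Let $(z_l)$ be a basis of $H^0(\bar T,\cO(1))$ in which $z_l$ is a
section of $\cH\otimes\cL^{e(l)}$. Let $p$ be the tuple of those $z_l$ with
$e(l)=0$; it is a basis of $H^0(A,\cH)$. From here on, $\hat h$ is the
N\'eron--Tate height attached to $\cH$.

Let $\Sigma$ be $S$-integral. Enlarge $S$ so that it contains $v$, all of these
data extend over $\cO_S$, and $\Sigma$ consists of integral points of the
extended torsor. For $w\in S$ fix continuous metrics on the $\cL_j$ over
$A(K_w)$, and define $\tau_w(x)\in\R^r$ by requiring
\begin{equation}\label{eq:tau}
|f(x)|_w=\|f(\pi x)\|_w\exp\langle e,\tau_w(x)\rangle
\end{equation}
for local sections $f$ of $\cL^e$. Put $\tau_w=0$ for $w\notin S$. There are
constants $c_w\geq1$, equal to $1$ for $w\notin S$, such that
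\begin{equation}\label{eq:coord}
|z_l(x)|_w\leq c_w\|p(x)\|_w\exp\langle e(l),\tau_w(x)\rangle
\qquad(x\in\Sigma).
\end{equation}
Both $\hat h(\pi x)$ and $\tau_w(x)$ are $O(h(x)+1)$; for the latter, use that
the $\cH\otimes\cL_j^{\pm1}$ are generated by global sections.

\begin{definition}
An \emph{integral sequence} is a point $x\in T(\K)$ given by a sequence $(x_n)$
in an $S$-integral set with $h(x_n)=O(h_n)$. We write $P=(P_n)$ for its image in
$A(\K)$. We call $x$ \emph{free} if $\K_0(x)$ has transcendence degree $r$ over
$\K_0(P)$.
\end{definition}

For an integral sequence, the limits
$$\tau_w^*=\lim\tau_w(x_n)/h_n\in\R^r,\qquad
P^*=\lim P_n/\sqrt{h_n}\in A(K)\otimes\R$$
exist, the second by the Mordell--Weil theorem. Put
$$\gamma=2\hat h(P^*)+r\sum_{w\in S}|\tau_w^*|.$$
Number the basis so that $z_0$ belongs to $p$ and
$|z_0(x_n)|_v=\|p(x_n)\|_v$ for almost all $n$, and put
$u=(z_l(x)/z_0(x))_l$.

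\emph{For the rest of this section, $x$ is free.} Let $V$ be the Zariski closure
of $P$ over $\K_0$, and let $s=\dim V$. The closure of $x$ in $\bar T$ is then
$X=\bar T\times_AV$, of dimension $s+r$.

Our choices will always be made in the following order. First come integer
parameters $m\geq2$, $\Lambda\geq1$, and $C\geq\Lambda$. Next come indices
$n_1,\ldots,n_m$ in a set $I\in\sU$, spaced as in
Proposition~\ref{prop:machine}. Then we choose a real number $a$, and finally a
positive integer $t$. We put
$$a_i=\big\lfloor\sqrt{a/h_{n_i}}\big\rfloor,\qquad d_i=ta_i^2,\qquad
\Theta=ta.$$
The symbol $o(1)$ denotes a quantity which, \emph{for fixed parameters}, becomes
arbitrarily small when $I$ is small enough, $a$ is large in terms of the $n_i$,
and $t$ is large in terms of everything else. For example
$d_ih_{n_i}=(1-o(1))\Theta$, while $\sum_id_i$ and $\sum_ih_{n_i}$ are
$o(1)\Theta$. Write $\bV=\prod_iV_{n_i}$, $\bX=\prod_iX_{n_i}$, and
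$\mathbf d=d_1\cdots d_m$.

On $A^m$ consider the line bundles
$$\cN=\bigotimes_i\mathrm{pr}_i^*\cH^{a_i^2},\qquad
\cD_\pm=\bigotimes_{i\in\Z/m\Z}
(a_i\mathrm{pr}_i\pm a_{i+1}\mathrm{pr}_{i+1})^*\cH.$$
They are generated by global sections, and $\cD_+\otimes\cD_-\simeq\cN^4$ by the
theorem of the cube. For $e=(e_1,\ldots,e_m)\in(\Z^r)^m$ write
$\cL^e=\bigotimes_i\mathrm{pr}_i^*\cL^{e_i}$.

\begin{lemma}\label{lem:volume}
Let $j_0$ be the dimension of the image of $\bV$ under the map
$(Q_i)_i\mapsto(a_iQ_i-a_{i+1}Q_{i+1})_i$. Then $0\leq ms-j_0\leq g$, and
$$\vol(\alpha,\beta):=
\frac{(\alpha\cD_-+\beta\cN)^{ms}\cdot\bV}{(ms)!\,(a_1\cdots a_m)^{2s}}
=\sum_{j=0}^{j_0}\gamma_j\alpha^j\beta^{ms-j}$$
with all $\gamma_j>0$. The polynomial $\vol$ does not depend on the $a_i$, and
for fixed $m$ it ranges over a finite set as the $n_i$ vary in $I$.
\end{lemma}

\begin{proof}
The map is a homomorphism whose kernel has dimension $g$, and $\cD_-$ is the
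pull-back under it of an ample bundle. This gives the bounds for $j_0$, and shows
that $\cD_-^j\cdot\cN^{ms-j}\cdot\bV$ is positive for $j\leq j_0$ and zero for
$j>j_0$. Both bundles are pull-backs of the corresponding bundles for
$a_1=\cdots=a_m=1$ under the isogeny $(a_1,\ldots,a_m)$. Push-forward under this
isogeny multiplies the homology class of $\bV$ by $(a_1\cdots a_m)^{2s}$. So we
may assume that all $a_i=1$. Since $4\cN-\cD_-$ is nef, the intersection numbers
are then integers between $0$ and $4^{ms}\cN^{ms}\cdot\bV$, and this bound
depends only on $m$, $s$, and $\deg V$.
\end{proof}

The weights that we allow form the set
$$\sE=\Big\{e\in(\Z^r)^m:\ |e_i|\leq\Lambda d_i\text{ for all }i,\quad
\Big|\sum_ie_i/d_i\Big|\leq1\Big\}.$$
A sum of $m$ independent uniform variables on $[-\Lambda,\Lambda]$ has an even
density which is non-increasing on $[0,m\Lambda]$. So it lies in $[-1,1]$ with
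probability at least $1/(m\Lambda)$, and
\begin{equation}\label{eq:slab}
\#\sE\geq(1-o(1))(2\Lambda)^{rm}(m\Lambda)^{-r}\,\mathbf d^{\,r}.
\end{equation}

\begin{lemma}\label{lem:nef}
There is a positive integer $C_0=C_0(m,\Lambda)$ such that
$\cD_-^{C_0t}\otimes\cN^t\otimes\cL^e$ is nef on $A^m$ for every $e\in\sE$.
\end{lemma}

\begin{proof}
Embed $K$ in $\C$, and let $\mathsf H$ and $\mathsf L_j$ be the hermitian forms
of $\cH$ and $\cL_j$. Rescale the $i$th tangent vector by $a_i$ and put
$\varepsilon_i=e_i/d_i$. The hermitian form of our bundle becomes $t$ times
$$C_0\sum_i\mathsf H(\zeta_i-\zeta_{i+1})+\sum_i\mathsf H(\zeta_i)
+\sum_{i,j}\varepsilon_{ij}\mathsf L_j(\zeta_i).$$
The first sum is non-negative and vanishes only when all the $\zeta_i$ are equal.
In that case the rest is at least $(m-1)\mathsf H(\zeta_1)$, because
$|\sum_i\varepsilon_i|\leq1$ and $\mathsf H+\sum_j\varepsilon_j'\mathsf L_j\geq0$
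whenever $|\varepsilon'|\leq1$. The $\varepsilon_i$ lie in a compact set
depending only on $m$ and $\Lambda$. By compactness of that set and of the unit
sphere, the form is positive definite for $C_0$ large.
\end{proof}

We require $C\geq C_0$, put $C'=C+C_0$, and define
$$\sV=\bigoplus_{e\in\sE}
H^0\big(\bV,\ \cD_-^{C't}\otimes\cN^{2t}\otimes\cL^e\big).$$
Each bundle here is the product of $(\cD_-^C\otimes\cN)^t$ and a nef bundle. By
Fujita's vanishing theorem \cite[Theorem~1.4.35]{Laz04}, its higher cohomology
vanishes for large $t$, uniformly in $e$. Its Euler characteristic is a
polynomial in $(t,e)$ of degree at most $ms$, whose part of degree $ms$ is given
by the top self-intersection, and $e=O(t)$. Therefore
\begin{equation}\label{eq:dimV}
\dim\sV\geq(1-o(1))\,\#\sE\cdot\vol(C,1)\,\mathbf d^{\,s}.
\end{equation}

Let $\beta_0,\ldots,\beta_q$ be the sections of $\cD_+$ obtained by multiplying
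together one pulled-back member of $p$ from each factor. They generate $\cD_+$,
and $q$ depends only on $m$ and $\cH$. Let $\psi$ be the morphism given by
$(\beta_j^{C't})_j$. For $Q_1,\ldots,Q_m\in A(\bar K)$ we have
\begin{equation}\label{eq:hpsi}
h(\psi(Q_1,\ldots,Q_m))=C't\sum_i\big(\hat h(a_iQ_i+a_{i+1}Q_{i+1})+O(1)\big).
\end{equation}
So $\psi$, composed with the projection to $A^m$, satisfies condition (a) of
Proposition~\ref{prop:machine} with $c_1$ depending only on the parameters.

Put $D_i=(4C'+2)d_i$, and write $z_{l,i}$ for $z_l$ on the $i$th factor. For
$G\in\sV$, the product $G\beta_j^{C't}$ is a section of $\cO(D_1,\ldots,D_m)$ on
$\bX$ all of whose weights lie in $\sE$. For large $t$, every section of that
bundle is a polynomial in the $z_{l,i}$. Let $\sM$ consist of the monomials of
multidegree $(D_i)$ with weight in $\sE$, divided by $\prod_iz_{0,i}^{D_i}$. Then
\begin{equation}\label{eq:Gj}
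G_j=G\beta_j^{C't}\Big/\prod_iz_{0,i}^{D_i}
\end{equation}
lies in the span of $\sM$. The tuple $(G_j)$ is everywhere proportional to
$\psi$, and it determines $G$. The point of the construction is that the error
term in the next lemma involves neither $\Lambda$ nor $C$.

\begin{lemma}\label{lem:cost}
There are $U_w\geq0$ such that $\log|M(\bu)|_w\leq U_w$ for all $M\in\sM$ and all
$w$, and
$$\sum_wU_w\leq h(\psi(\bu))+(\gamma m+o(1))\Theta.$$
\end{lemma}

\begin{proof}
By \eqref{eq:coord} we may take
$$U_w=\sum_iD_i\log\frac{c_w\|p(x_{n_i})\|_w}{|z_0(x_{n_i})|_w}
+\max_{e\in\sE}\sum_i\langle e_i,\tau_w(x_{n_i})\rangle.$$
Both parts are non-negative. The first parts add up to
$((4C'+2)m\hat h(P^*)+o(1))\Theta$. The second part is zero for $w\notin S$,
while for $w\in S$ and $e\in\sE$ we have
$$\sum_i\langle e_i,\tau_w(x_{n_i})\rangle
=\Big(\Big\langle\sum_ie_i/d_i,\ \tau_w^*\Big\rangle+o(1)\Big)\Theta
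\leq(r|\tau_w^*|+o(1))\Theta.$$
Finally $a_iP_{n_i}/\sqrt a=P^*+o(1)$, so \eqref{eq:hpsi} gives
$h(\psi(\bu))=(4C'm\hat h(P^*)+o(1))\Theta$.
\end{proof}

\section{There is no cancellation: the proof of Theorem~\ref{thm:general}}
\label{sec:cancel}

\begin{proposition}\label{prop:trivial}
If $x$ is a free integral sequence and $\tau_v^*=0$, then $\omega$ is trivial on
$\K_0(x)$.
\end{proposition}

\begin{proof}
By \eqref{eq:coord} and the choice of $z_0$, we have $\omega\geq0$ on $\K_0[u]$.
Suppose that the conclusion fails. Then some non-zero $f\in\K_0[u]$ has
$\omega(f)>0$, and in particular $\nu=s+r\geq1$. Write
$f=\tilde f(z)/z_0^b$, where $\tilde f$ is a form of degree $b\geq1$ over $\K_0$.
Let $\tilde f_i$ be its specialization at $n_i$, let $Z_i$ be the Cartier divisor
$\tilde f_i=0$ on $X_{n_i}$, and put $\bZ=\prod_iZ_i$. Choose
$$m=g+r+2,\qquad\lambda\in\N\ \text{ with }\ \lambda\omega(f)>\gamma m+1,$$
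and let $\Lambda\geq b\lambda$.

On $\bX$ put $\cP=\cO(a_1^2,\ldots,a_m^2)$ and
$\cB=\cD_-^{C'}\otimes\cP^{\Lambda+2}$; both are ample. For $G\in\sV$, the
product $G\prod_iz_{0,i}^{\Lambda d_i}$ is a section of $\cB^t$. Let $\sV'$
consist of those $G$ for which this section vanishes on the subscheme
$\prod_i(\lambda d_iZ_i)$. We first show that $\sV'$ is large.

The structure sheaf of this subscheme has a filtration with
$\lambda^m\mathbf d$ quotients, each of the form
$\cO_{\bZ}(-bj_1,\ldots,-bj_m)$ with $j_i\geq0$. Each quotient embeds in
$\cO_{\bZ}$, by multiplication by powers of linear forms which avoid the
associated points of the $Z_i$. Hence
$$\dim\sV/\sV'\leq\lambda^m\mathbf d\cdot h^0(\bZ,\cB^t)
=(1+o(1))\,\lambda^m\mathbf d\,
\frac{t^{m(\nu-1)}\,\cB^{m(\nu-1)}\cdot\bZ}{(m(\nu-1))!}.$$
The number $\cD_-^j\cdot\cP^{m(\nu-1)-j}\cdot\bZ$ is zero for $j>j_0$, since
$\cD_-$ is pulled back from a variety of dimension $j_0$. For every $j$ it is
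$O((a_1\cdots a_m)^{2(\nu-1)})$, since a fixed multiple of $\cP$ exceeds $\cD_-$
by a nef class and $\deg Z_i=b\deg X$. Moreover, Lemma~\ref{lem:volume} gives
$$m(\nu-1)-j_0\leq mr-m+g=mr-r-2.$$
Expanding $\cB^{m(\nu-1)}$ and using $C'\leq2C$, we obtain
$$\dim\sV/\sV'\ll\big(C^{j_0}\Lambda^{mr-r-2}+C^{j_0-1}\Lambda^{m\nu}\big)
\mathbf d^{\,\nu}.$$
On the other hand, \eqref{eq:slab} and \eqref{eq:dimV} give
$$\dim\sV\gg C^{j_0}\Lambda^{mr-r}\,\mathbf d^{\,\nu}.$$
The implied constants do not depend on $\Lambda$, $C$, the $n_i$, $a$, or $t$. We
fix $\Lambda$ large and then $C$ large, so that $\dim\sV'\geq\frac12\dim\sV$.

Let $G\in\sV'$. Then $G\beta_j^{C't}\prod_iz_{0,i}^{\Lambda d_i}$ lies in
$\bigotimes_iH^0(X_{n_i},\cO(D_i+\Lambda d_i))$ and is killed by the tensor
product of the restriction maps to the schemes $\lambda d_iZ_i$. The kernel of a
tensor product of linear maps is the sum of the subspaces given by the kernels of
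the factors. So this section has the form $\sum_i\tilde f_i^{\lambda d_i}F_i$,
where each $F_i$ is a section of multidegree at least $(D_1,\ldots,D_m)$, hence a
polynomial for large $t$.

Regard $f$ as one more coordinate, denoted by $f_i$ in the $i$th block. We have
shown that the functions \eqref{eq:Gj} lie in the span of the set $\sM'$ of
monomials $f_i^{\lambda d_i}M$, where $1\leq i\leq m$ and $M$ is a monomial in
the $u$-coordinates of degree at most $D_k+\Lambda d_k$ in the $k$th block for
each $k$. As $\omega\geq0$ on the coordinates of $u$, the logarithm of the
$v$-adic absolute value of each of these monomials at our point is at most
$-(\lambda\omega(f)-o(1))\Theta$.

Apply Proposition~\ref{prop:machine} to the point $(u,f)$; the constant $c_1$
depends only on the parameters already fixed. Together with
Lemma~\ref{lem:cost}, it gives
$$0\leq\gamma m-\lambda\omega(f)+\tfrac12+o(1),$$
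contrary to the choice of $\lambda$.
\end{proof}

Now let $x$ be any integral sequence. Choose rational sections $\ell_j$ of
$\cL_j$ which generate $\cL_j$ at $P$, and put $\theta_j=\ell_j(x)\in\K^*$. Then
$\K_0(x)=\K_0(P,\theta_1,\ldots,\theta_r)$.

\begin{definition}
A \emph{term} of $x$ is an element of $\K_0(P)^*\theta^e$ for some $e\in\Z^r$.
\end{definition}

The terms form a group which does not depend on the $\ell_j$. If a homogeneous
function is regular and non-zero at $x$, then its value there is a term.

\begin{proposition}\label{prop:terms}
Let $\eta_1,\ldots,\eta_N$ be terms of an integral sequence with
$\omega(\eta_i)=\alpha$ for all $i$. Then $\eta_1+\cdots+\eta_N$ is zero or has
valuation $\alpha$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:trivial} with $r=0$ shows that $\omega$ is trivial on
$\K_0(P)$. Up to bounded factors, $\|\ell_j(P_n)\|_v^{-1}$ is the maximum of
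$|(z_l/\ell_jz_0)(P_n)|_v$ over those $z_l$ which are sections of
$\cH\otimes\cL_j$. These ratios define elements of $\K_0(P)$, so
$\lim\log\|\ell_j(P_n)\|_v/h_n=0$. By \eqref{eq:tau}, every element of
$\K_0(P)^*\theta^e$ has valuation $-\langle e,\tau_v^*\rangle$.

After dividing by $\eta_1$ we may assume that $\alpha=0$. Then
$\eta_i\in\K_0(P)^*\theta^{e_i}$ with $\langle e_i,\tau_v^*\rangle=0$. Renumber
so that $\theta^{e_1},\ldots,\theta^{e_{r'}}$ is a transcendence basis of
$\K_0(P,\eta_1,\ldots,\eta_N)$ over $\K_0(P)$. The image $x'$ of $x$ in the
torsor attached to $\cL^{e_1},\ldots,\cL^{e_{r'}}$ is a free integral sequence,
and its vector $\tau_v^*$ is zero. By Proposition~\ref{prop:trivial}, $\omega$ is
trivial on $\K_0(x')$. It is therefore trivial on the algebraic extension
$\K_0(P,\eta_1,\ldots,\eta_N)$, which contains the sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
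Suppose that for each $n$ there is a point $x_n$, satisfying the stated
conditions, at which \eqref{eq:main} fails with $c=1/n$. Each point occurs only
finitely often, so $h_n=1+h(x_n)$ tends to infinity. Let $x$ be the resulting
integral sequence. The $f_i(x)$ are terms; let $\alpha$ be the least of their
valuations. The sum of those of valuation $\alpha$ is non-zero by hypothesis, so
it has valuation $\alpha$ by Proposition~\ref{prop:terms}. Hence
$\omega(\sum_if_i(x))=\alpha$. But the failure of \eqref{eq:main} gives
$\omega(\sum_if_i(x))\geq\alpha+\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
We use Example~\ref{ex:cone}. By Siegel's theorem, $h(x_P)=O(\log B(P)+1)$ and
only finitely many $P$ have $B(P)$ below a given bound. For (i), apply
Theorem~\ref{thm:general} at the real place to the functions $aW$ and $-bW'$ on
$T_E\times T_{E'}$. For (ii), apply it at each $p\in S$ to the functions $W$ and
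$a$ on $T_E$. This gives $|B(P)+a|_p\gg B(P)^{-\epsilon'}$ for every
$\epsilon'>0$ when $B(P)\neq-a$, and we take the product over $p\in S$.
\end{proof}

\section{The proof of Theorem~\ref{thm:series}}
As in \cite{CZ02,Ngu20}, we will split a partial sum into an initial part of
small height and a long block of terms. The initial part is not an $S$-integer,
so the loss that it causes must not grow too quickly with the length of the
block. In the next result the loss does not depend on the block at all.

\begin{proposition}\label{prop:Roth}
Let $x$ be an integral sequence and let $\varphi\in\K_0(x)$ satisfy
$\omega(\varphi)\geq0$. If $\rho\in\K$ is transcendental over $\K_0(x)$, then
$\omega(\rho-\varphi)\leq3\hgt(\rho)$.
\end{proposition}

\begin{proof}
Put $f=\rho-\varphi$ and suppose that $\omega(f)>3\hgt(\rho)$. Keep only those
$\cL_j$ for which $\theta_j$ belongs to a chosen transcendence basis over
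$\K_0(P)$. In this way we may assume that $x$ is free and that $\varphi$ lies in
a finite extension of $\K_0(x)$ inside $\K$, with basis
$\chi_1,\ldots,\chi_\Delta$. There are forms $Q_0$ and $Q_{ll'}$ over $\K_0$, of
a common degree $b\geq1$, such that $Q_0(u)\neq0$ and
\begin{equation}\label{eq:mult}
Q_0(u)\,\varphi\chi_l=\sum_{l'}Q_{ll'}(u)\chi_{l'}.
\end{equation}
Choose $\lambda\in\N$ with $\lambda(\omega(f)/3-\hgt(\rho))>\gamma+1$. Let $m$ be
large and put $\Lambda=mb\lambda$. We will apply Proposition~\ref{prop:machine}
to the point $(u,\chi_1,\ldots,\chi_\Delta,\varphi,\rho,f)$, for which
$\nu=s+r+1$.

Below, $\mathbf j$ and $\mathbf k$ range over the integer vectors whose $i$th
entry lies in $[0,\lambda d_i]$, and $\mathbf l$ ranges over
$\{1,\ldots,\Delta\}^m$. Symbols such as $\rho^{\mathbf k}$ and
$\chi_{\mathbf l}$ denote the corresponding products over the $m$ blocks.
Consider the expressions
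$$G=\sum_{\mathbf k,\mathbf l}\rho^{\mathbf k}\chi_{\mathbf l}\,
G_{\mathbf k,\mathbf l},\qquad G_{\mathbf k,\mathbf l}\in\sV.$$
They form a space of dimension $\Delta^m\prod_i(\lambda d_i+1)\dim\sV$. The
functions $\rho^{\mathbf k}\chi_{\mathbf l}$ on $\bY$ are linearly independent
over $K(\bX)$, so the tuple $(G_j)$ defined by \eqref{eq:Gj} still determines
$G$. Substituting $\rho=f+\varphi$ gives
$$G=\sum_{\mathbf j}f^{\mathbf j}G^{(\mathbf j)},\qquad
G^{(\mathbf j)}=\sum_{\mathbf k\geq\mathbf j}\sum_{\mathbf l}
\binom{\mathbf k}{\mathbf j}\varphi^{\mathbf k-\mathbf j}\chi_{\mathbf l}\,
G_{\mathbf k,\mathbf l}.$$
We impose the conditions
\begin{equation}\label{eq:conditions}
G^{(\mathbf j)}=0\quad\text{whenever}\quad\sum_ij_i/d_i<\lambda m/3.
\end{equation}
By Hoeffding's inequality, these concern a proportion at most $e^{-m/18}$ of all
$\mathbf j$.

To count the linear conditions for one $\mathbf j$, multiply $G^{(\mathbf j)}$ by
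$Q_0^{\lambda d_i}$ in the $i$th block, for every $i$. By \eqref{eq:mult}, the
result is a combination of the $\chi_{\mathbf l}$ with coefficients in
$$\sV^+=\bigoplus_{|e_i|\leq(\Lambda+b\lambda)d_i}
H^0\big(\bV,\ \cD_-^{C't}\otimes\cN^{(2+b\lambda)t}\otimes\cL^e\big).$$
So there are at most $\Delta^m\dim\sV^+$ conditions. For each $e$ in this sum,
the bundle $\cN^{(5\Lambda-2-b\lambda)t}\otimes\cL^{-e}$ is generated by global
sections. Hence each summand embeds in
$H^0(\bV,\cD_-^{C't}\otimes\cN^{5\Lambda t})$, and
$$\dim\sV^+\leq(1+o(1))(2\Lambda)^{rm}(1+1/m)^{rm}
\vol(C',5\Lambda)\,\mathbf d^{\,r+s}.$$
By Lemma~\ref{lem:volume}, as $C\to\infty$ the ratio
$\vol(C',5\Lambda)/\vol(C,1)$ tends, uniformly in the $n_i$, to
$(5\Lambda)^{ms-j_0}\leq(5\Lambda)^g$. Comparing with \eqref{eq:slab} and
\eqref{eq:dimV}, we get for $C$ large in terms of $m$:
$$\frac{\dim\sV^+}{\dim\sV}\leq2\cdot3^r(m\Lambda)^r(5\Lambda)^g.$$
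The right side is a polynomial in $m$. Fix $m$ so that it is less than
$\frac12e^{m/18}$, and then fix $C$. The solutions of \eqref{eq:conditions} then
form a subspace of at least half the dimension, and this is
$\gg\mathbf d^{\,\nu}$.

For such a solution, each $G_j$ lies in the span of the monomials
$\rho^{\mathbf k}\chi_{\mathbf l}M$ with $M\in\sM$. It also lies in the span of
the monomials $f^{\mathbf j}\varphi^{\mathbf k}\chi_{\mathbf l}M$ with $M\in\sM$
and $\sum_ij_i/d_i\geq\lambda m/3$. In Proposition~\ref{prop:machine} we use the
second set at $v$ and the first set elsewhere. The contributions of the various
factors to the right side are bounded as follows:
\begin{itemize}
\item the $M$ contribute at most $\sum_wU_w$;
\item the $\chi_{\mathbf l}$ contribute $O(\sum_ih_{n_i})=o(1)\Theta$;
\item the $\rho^{\mathbf k}$ contribute at most
$(\lambda m\hgt(\rho)+o(1))\Theta$;
\item the $f^{\mathbf j}\varphi^{\mathbf k}$ contribute at most
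$-(\lambda m\omega(f)/3-o(1))\Theta$.
\end{itemize}
By Lemma~\ref{lem:cost} we obtain
$$0\leq\gamma m-\lambda m\big(\omega(f)/3-\hgt(\rho)\big)+\tfrac12+o(1),$$
contrary to the choice of $\lambda$.
\end{proof}

Assume now, in the notation of Theorem~\ref{thm:series}, that
$\xi=\sum_kc_k/B(P_k)$ is algebraic. Let $K\subset\C$ be a number field
containing $\xi$ and all the $c_k$, and let $v$ be the place given by this
embedding. Let $s_n$ be the $n$th partial sum and put $h_n=1+\log B(P_n)$. By
Siegel's theorem there is $c'>1$ such that $h_{n+1}\geq c'h_n$ for large $n$, and
$h(c_n)=o(h_n)$. Hence
$$h(s_n)=O(h_n),\qquad|\xi-s_n|=\exp\big(-(1+o(1))h_{n+1}\big)
\qquad(n\to\infty).$$
Liouville's inequality for the non-zero element $\xi-s_n$ of $K$ then gives
$h_{n+1}=O(h_n)$.

Form $\K$, $\K_0$, and $\omega$ from these $h_n$. For $j\in\Z$, define elements
of $\K$ and positive real numbers by
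$$b_j=\big(c_{n+j}/B(P_{n+j})\big)_n,\qquad\sigma_j=(s_{n+j})_n,\qquad
\alpha_j=\epsilon_v\lim h_{n+j}/h_n.$$
There is a constant $C_1$, independent of $j$, such that
\begin{equation}\label{eq:data}
\omega(b_j)=\alpha_j,\qquad\omega(\xi-\sigma_j)=\alpha_{j+1},\qquad
\hgt(\sigma_j)\leq C_1\alpha_j,\qquad\alpha_{j+1}\geq c'\alpha_j.
\end{equation}
For each $J\geq1$, the points $(x_{P_{n+j}})_{|j|\leq J}$ define an integral
sequence $x^{[J]}$ on $T_E^{2J+1}$, and the $b_j$ with $|j|\leq J$ are among its
terms. Let $F$ be the union of the increasing sequence of fields $\K_0(x^{[J]})$.

\begin{lemma}\label{lem:alg}
The element $\sigma_0$ is algebraic over $F$.
\end{lemma}

\begin{proof}
Otherwise $\rho=\sigma_{-J}=\sigma_0-\sum_{-J<j\leq0}b_j$ is transcendental over
$F$ for every $J$. Put $\varphi=\xi-\sum_{-J<j\leq0}b_j$, so that
$\omega(\varphi)\geq0$ and $\rho-\varphi=\sigma_0-\xi$.
Proposition~\ref{prop:Roth} and \eqref{eq:data} give
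$\alpha_1\leq3C_1\alpha_{-J}$. This is false for large $J$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:series}]
We adapt the classical proof, by differential equations, that a power series with
large gaps is not algebraic. Let $R$ be the additive group generated by the terms
of all the $x^{[J]}$. It is a ring with field of fractions $F$. Let $R_\alpha$ be
the subgroup generated by the terms of valuation $\alpha$. By
Proposition~\ref{prop:terms}, every non-zero element of $R_\alpha$ has valuation
$\alpha$. So $R=\bigoplus_{\alpha\in\R}R_\alpha$ is a graded ring, and the
valuation of a non-zero element is the least degree occurring in it.

Choose a $\Q$-linear map $\Psi:\R\to\Q$ taking infinitely many values on the
infinite set $\{\alpha_j:j\geq1\}$. If this set spans a space of finite
dimension, one of the coordinates in a basis will do; otherwise we prescribe
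distinct values on an infinite independent subset. Let $\partial$ be the
derivation of $R$ which acts on $R_\alpha$ as multiplication by $\Psi(\alpha)$.
It extends uniquely to $F$ and to the algebraic closure of $F$ in $\K$. We have
$\omega(\partial a)\geq\omega(a)$ for $a\in R$, and hence for $a\in F$ by the
quotient rule.

Call a sequence $(a_J)_{J\geq1}$ in $\K$ \emph{small} if
$\omega(a_J)\geq\alpha_{J+1}-O(1)$. We claim that if $a\in\K$ is algebraic over
$F$, $a_J\in F$, and $(a-a_J)$ is small, then $(\partial a-\partial a_J)$ is
small. Let $\Pi$ be the minimal polynomial of $a$, and let $\Pi^\partial$ be
obtained by applying $\partial$ to its coefficients. The valuations of $a_J$ and
$\partial a_J$ are bounded below. The sequence $\Pi(a_J)$ is small and lies in
$F$, so
$$\partial(\Pi(a_J))=\Pi^\partial(a_J)+\Pi'(a_J)\,\partial a_J$$
is small. Therefore $\Pi^\partial(a)+\Pi'(a)\,\partial a_J$ is small. It equals
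$\Pi'(a)(\partial a_J-\partial a)$, and $\Pi'(a)\neq0$. This proves the claim.

By Lemma~\ref{lem:alg}, $y=\xi-\sigma_0$ is algebraic over $F$. Put
$y_J=b_1+\cdots+b_J$. By \eqref{eq:data} and the claim,
$(\partial^iy-\partial^iy_J)$ is small for each $i\geq0$. All the $\partial^iy$
lie in the finite extension $F(y)$, so $Ly=0$ for some non-zero operator
$L=\sum_il_i\partial^i$ with $l_i\in R$. Thus $(Ly_J)$ is small. But $Ly_J$ is an
element of $R$ all of whose homogeneous components have degree at most
$\alpha_J+O(1)$. Since $\alpha_{J+1}-\alpha_J\to\infty$, we conclude that
$Ly_J=0$ for all large $J$. Taking differences gives
$$0=Lb_J=b_J\sum_il_i\,\Psi(\alpha_J)^i$$
for all large $J$. So the non-zero polynomial $\sum_il_iU^i$ has infinitely many
roots. This contradiction shows that $\xi$ is transcendental. The last assertion
of the theorem follows from $\hat h(nP)=n^2\hat h(P)$.
\end{proof}

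\begin{thebibliography}{BBHOS25}

\bibitem[BBHOS25]{BBHOS25}
A.~B\'erczes, S.~Bhakta, L.~Hajdu, A.~Ostafe, and I.~E. Shparlinski,
\emph{Multiplicative dependence in the denominators of points of elliptic
curves}, arXiv:2510.05462.

\bibitem[BG06]{BG06}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge
University Press, 2006.

\bibitem[Bha26]{Bha26}
S.~Bhakta, \emph{Perfect powers in the product of denominators of elliptic
curves}, arXiv:2606.00466.

\bibitem[Bom90]{Bom90}
E.~Bombieri, \emph{The Mordell conjecture revisited}, Ann. Scuola Norm. Sup.
Pisa Cl. Sci. (4) \textbf{17} (1990), 615--640.

\bibitem[CZ02]{CZ02}
P.~Corvaja and U.~Zannier, \emph{Some new applications of the subspace theorem},
Compositio Math. \textbf{131} (2002), 319--340.

\bibitem[EG80]{EG80}
P.~Erd\H{o}s and R.~L. Graham, \emph{Old and new problems and results in
combinatorial number theory}, Monogr. Enseign. Math., vol.~28, Geneva, 1980.

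\bibitem[Eve84]{Eve84}
J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio
Math. \textbf{53} (1984), 225--244.

\bibitem[Eve95]{Eve95}
J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an
improvement of Roth's lemma}, Acta Arith. \textbf{73} (1995), 215--248.

\bibitem[Fal91]{Fal91}
G.~Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of
Math. (2) \textbf{133} (1991), 549--576.

\bibitem[Laz04]{Laz04}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Ngu20]{Ngu20}
K.~D. Nguyen, \emph{Transcendental series of reciprocals of Fibonacci and Lucas
numbers}, arXiv:2009.02446.

\bibitem[PS82]{PS82}
A.~J. van der Poorten and H.~P. Schlickewei, \emph{The growth conditions for
recurrence sequences}, Macquarie Math. Reports 82-0041, 1982.

\bibitem[RR75]{RR75}
A.~Robinson and P.~Roquette, \emph{On the finiteness theorem of Siegel and Mahler
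concerning diophantine equations}, J. Number Theory \textbf{7} (1975), 121--176.

\bibitem[Sil88]{Sil88}
J.~H. Silverman, \emph{Wieferich's criterion and the $abc$-conjecture}, J. Number
Theory \textbf{30} (1988), 226--237.

\bibitem[Sil09]{Sil09}
J.~H. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Springer,
2009.

\bibitem[Voj87]{Voj87}
P.~Vojta, \emph{Diophantine approximations and value distribution theory},
Lecture Notes in Math., vol.~1239, Springer, 1987.

\bibitem[Voj91]{Voj91}
P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. (2)
\textbf{133} (1991), 509--548.

\bibitem[Voj96]{Voj96}
P.~Vojta, \emph{Roth's theorem with moving targets}, Amer. J. Math. \textbf{118}
(1996), 989--996.

\bibitem[Voj99]{Voj99}
P.~Vojta, \emph{Integral points on subvarieties of semiabelian varieties, II},
Amer. J. Math. \textbf{121} (1999), 283--313.

\end{thebibliography}
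\end{document}
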